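\documentclass{article}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{palatino}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cite}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\la}{{\langle}}
\newcommand{\ra}{{\rangle}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\title{Small-time global exact controllability for the Vlasov--Poisson system on $\T^n$ via an arbitrary control region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Vlasov--Poisson system on the torus $\T^n$, driven by a source of particles supported in an open set $\omega$. We prove that any two states with the same total charge can be joined exactly, in any positive time, for every dimension and every nonempty $\omega$. Since the work of Glass in 2003, this was known only for small data in dimension two, or when $\omega$ contains a hyperplane of the torus. We allow a bounded external force or, for compactly supported data, an arbitrary magnetic field. For a plasma of ions and electrons, the distributions can be kept nonnegative. The proof rests on a small-time limit: a strong impulse followed by a short free flight displaces the particles along a gradient field. By repeating this operation on faster and faster time scales, we carry the plasma through $\omega$ without creating caustics, so that its own field remains a perturbation. Arbitrarily fast particles are treated by induction on the dimension.
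\end{abstract}

\textbf{MSC codes.} 35Q83, 93B05, 93C20

\section{Introduction}
\subsection{The model}
A collisionless plasma made of $N\geq1$ species, in the periodic box $\T^n=\R^n/\Z^n$, is described by the Vlasov--Poisson system
\begin{equation}\label{VP}\tag{VP}
\begin{cases}
\partial_t f_\alpha+v\cdot\nabla_x f_\alpha+(\sigma_\alpha\nabla\phi+F_\alpha)\cdot\nabla_v f_\alpha=G_\alpha,\qquad \alpha=1,\dots,N,\\[1mm]
\displaystyle\Delta\phi=\rho-\int_{\T^n}\rho\,dx,\qquad \rho=\sum_{\alpha=1}^N q_\alpha\int_{\R^n}f_\alpha\,dv.
\end{cases}
\end{equation}
Here $f_\alpha(t,x,v)$ is the distribution of the species $\alpha$, with $(t,x,v)\in[0,T]\times\T^n\times\R^n$. The constants $q_\alpha$ and $\sigma_\alpha$ are its charge and its charge-to-mass ratio, and we only assume that they are nonzero. The choice $N=1$, $q_1=1$ gives the usual electrostatic model if $\sigma_1=1$, and the gravitational one if $\sigma_1=-1$. We call $\int\rho\,dx$ the \emph{total charge}.

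The \emph{control} $G=(G_\alpha)$ is a continuous function that vanishes for $x$ outside a compact subset of a given open set $\omega\subset\T^n$. It injects and removes particles in $\omega$. It therefore also acts on the rest of the torus, through the field of the charges that it creates.

We fix $\gamma>n$, write $\la v\ra=(1+|v|^2)^{1/2}$, and denote by $\cD_\gamma$ the space of $f\in C^1(\T^n\times\R^n,\R)$ such that
$$\|f\|_\gamma:=\sup_{x,v}\,\la v\ra^\gamma\big(|f|+|\nabla_{x,v}f|\big)<\infty.$$
A \emph{classical solution} is a $C^1$ solution of \eqref{VP} with $\sup_t\|f_\alpha(t)\|_\gamma<\infty$ for all $\alpha$. The external forces $F_\alpha\in C^1([0,T]\times\T^n\times\R^n,\R^n)$ are given, and we make one of the following assumptions.
\begin{itemize}
\item[(H1)] $F_\alpha$, $\nabla_xF_\alpha$ and $\nabla_vF_\alpha$ are bounded.
\item[(H2)] $|F_\alpha|+|\nabla_xF_\alpha|\leq C\la v\ra$, $\nabla_vF_\alpha$ is bounded, and the initial and final data are compactly supported.
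\end{itemize}
The first one includes the case $F_\alpha=0$. The second one includes the Lorentz force of any $C^1$ magnetic field.

\subsection{The main results}
Our main result is that \eqref{VP} is globally exactly controllable, with no condition on the time, the dimension, or the control region.

\begin{theorem}\label{thm:main}
Let $n\geq1$, $T>0$, and let $\omega\subset\T^n$ be a nonempty open set. Let $f^0,f^1\in\cD_\gamma^N$ have the same total charge, and assume (H1) or (H2). Then there exists a control $G$ supported in $\omega$ such that \eqref{VP} has a unique classical solution with $f(0)=f^0$, and this solution satisfies
$$f(T)=f^1.$$
Its total charge is constant in time. If $f^0$ and $f^1$ are nonnegative, then $f(t,x,v)\geq0$ for all $x\notin\omega$.
\end{theorem}

Inside $\omega$, the control has to create charges of both signs. With a single species, $f$ is therefore allowed to change sign there, as in the earlier works \cite{glass,GHK1}. This is not needed when both signs are present in the plasma.

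\begin{theorem}\label{thm:positive}
In the setting of Theorem \ref{thm:main}, assume that $q_1>0>q_2$ and that $f^0,f^1$ are nonnegative. Then the control can be chosen so that, in addition, all the $f_\alpha$ are nonnegative everywhere.
\end{theorem}

The support condition in (H2) cannot be removed.

\begin{proposition}\label{prop:sharp}
Let $n=2$, $N=1$, $F=\sin(2\pi x_2)\,(v_2,-v_1)$, and assume that $\overline\omega$ does not meet $\{x_2=0\}$. If $f^0\in\cD_\gamma$ is everywhere positive and $f^1$ is compactly supported, then no classical solution joins $f^0$ to $f^1$, for any $T>0$ and any control supported in $\omega$.
\end{proposition}

This control problem was introduced by Glass \cite{glass}, for one species and $F=0$. He proved two theorems. The first one gives exact controllability between \emph{small} data for any $\omega$, in dimension $n=2$. The second one gives global exact controllability in any dimension, when $\omega$ \emph{contains a hyperplane} of the torus. Glass and Han-Kwan \cite{GHK1} extended both theorems to bounded external forces. They also obtained a local result in dimension two for magnetic fields that satisfy a geometric condition. To our knowledge, the question for a general $\omega$ has remained open since then, for large data when $n\geq2$, and even for small data when $n\geq3$. Compared with these works, the new points are the following.
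\begin{itemize}
\item The restrictions on the size of the data, on the dimension and on $\omega$ are all removed. For instance, a three-dimensional plasma can be controlled from an arbitrarily small ball.
\item For compactly supported data, no condition on the magnetic field is required.
\item With ions and electrons, the whole trajectory is physically admissible, including in the control region.
\end{itemize}

\subsection{The technique}
We adapt the strategy of Duca and Pozzoli \cite{DP} for the nonlinear Schr\"odinger equation. They conjugate a short evolution by a large impulse to obtain a direction that is not directly accessible. They then iterate this operation, and show that the nonlinearity is negligible in small times.

In our setting, the available potentials $\theta$ are those generated by charges in $\omega$, so they are harmonic outside $\omega$. An impulse acts on a particle by $K_\theta(x,v)=(x,v+\nabla\theta(x))$, and a free flight by $D_\tau(x,v)=(x+\tau v,v)$. The conjugated dynamics is
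\begin{equation}\label{eq:conj}
K_{-\theta/\tau}\circ D_\tau\circ K_{\theta/\tau}(x,v)=\Big(y,\;v+\frac{\nabla\theta(x)-\nabla\theta(y)}{\tau}\Big),\qquad y=x+\nabla\theta(x)+\tau v.
\end{equation}
As $\tau\to0$, the position tends to $x+\nabla\theta(x)$, uniformly for bounded $v$. A force thus produces a displacement. Unlike in \cite{DP}, the other component of \eqref{eq:conj} diverges. We do not try to correct it, and we even omit the last impulse. Instead, each step is performed so much faster than the previous one that the velocities inherited from the past are negligible. In this way the positions can follow any succession of gradient flows, and these flows are rich enough to bring every particle into $\omega$, where it is absorbed.

Two more ingredients are needed. First, strong fields tend to focus the plasma, and the self-consistent field is then no longer small. Our steps are close to the identity in $C^1$, so no caustic appears and the density stays bounded. This is what allows large data in every dimension. Secondly, the data may contain particles of arbitrarily large velocity, for which the limit in \eqref{eq:conj} is not uniform. Such a particle only feels the average of the potential over a subtorus. This leads to the same problem on a torus of lower dimension, and we conclude by induction.

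\subsection{Other literature}
The use of large controls on short intervals to generate new directions in a PDE goes back to Agrachev and Sarychev \cite{AS}. It was brought to the Schr\"odinger equation by Duca and Nersesyan \cite{DN}; see \cite{nersesyan} for a recent exact controllability result on the circle. Beauchard and Pozzoli \cite{BP} obtained gradient flows from phases and worked with closed semigroups of reachable maps, as we do in Section \ref{sec:saturation}. Kazandjian, Pozzoli and Sigalotti \cite{KPS} studied the classical counterpart, namely the approximate controllability of linear Liouville equations by external potentials.

Several other ideas are borrowed. Sending the pieces of a domain one after the other to the control region, by potential flows, is the return method used by Coron \cite{coron} and Glass \cite{glassEuler} for the Euler equation. From \cite{glass} we take the general scheme for \eqref{VP}: reference charges in $\omega$, absorption along characteristics, separate treatment of slow and fast particles, scaling and time reversal. The reduction to subtori is reminiscent of the work of Anantharaman and Maci\`a \cite{AM} on the Schr\"odinger equation.

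Local controllability is also known for the two-dimensional Vlasov--Maxwell \cite{GHK2} and Vlasov--Stokes \cite{moyano} systems, which we do not address here. Nor do we know whether a single species can be kept nonnegative inside $\omega$.

\subsection{Structure of the paper}
Section \ref{sec:prelim} contains the uniqueness of solutions and the notion of a draining pulse. In Section \ref{sec:linear} we prove two small-time limits for particles in a prescribed field. In Section \ref{sec:nonlinear} we show that a draining pulse, run fast enough, also empties the nonlinear system. Draining pulses are constructed in Section \ref{sec:saturation}, and the main results are proved in Section \ref{sec:proof}.

\section{Preliminaries and well-posedness}\label{sec:prelim}
The controlled solution will be constructed together with the control, so we only need uniqueness.

\begin{proposition}\label{prop:unique}
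If $|F_\alpha|\leq C\la v\ra$, then \eqref{VP} has at most one classical solution for a given control and a given initial state.
\end{proposition}
\begin{proof}
Let $f,f'$ be two solutions and $d(t)=\sum_\alpha\sup_{x,v}\la v\ra^\gamma|f_\alpha-f'_\alpha|(t)$. Since $\gamma>n$, we have $\|\nabla\phi-\nabla\phi'\|_\infty\leq Cd$. Along the characteristics of $f_\alpha$, the weight $\la v\ra$ varies by a bounded factor, and $f_\alpha-f'_\alpha$ has derivative $\sigma_\alpha(\nabla\phi'-\nabla\phi)\cdot\nabla_vf'_\alpha$. Hence $d(t)\leq C\int_0^td$, and $d=0$.
\end{proof}

Because of the induction, the following definitions are given on a general flat torus $\T=E/\Gamma$, where $\Gamma$ is a lattice of full rank in a Euclidean space $E$. We fix a smooth function $\chi\geq0$ on $\T$, not identically zero, and we set
$$O=\{\chi>0\},\qquad \cP=\{\theta\in C^\infty(\T,\R):\ \supp\Delta\theta\subset O\}.$$
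On $\T^n$, we always choose $\chi$ with $\supp\chi\subset\omega$ and $\int\chi=1$.

A \emph{pulse} of duration $T_\Phi>0$ is a finite sum $\Phi(t,x)=\sum_ja_j(t)\theta_j(x)$, with $a_j\in C_c^\infty(0,T_\Phi)$ and $\theta_j\in\cP$. We denote by $(X_\Phi,V_\Phi)(t,x,v)$ the solution of
$$\dot X=V,\qquad\dot V=\nabla\Phi(t,X),\qquad (X,V)(0)=(x,v),$$
and by $p_\Phi(x)=X_\Phi(T_\Phi,x,0)$ the final position of a particle that starts at rest.

\begin{definition}
A pulse $\Phi$ \emph{catches} a set $A\subset\T\times E$ if
$$\inf_{(x,v)\in A}\int_0^{T_\Phi}\chi(X_\Phi(t,x,v))\,dt>0.$$
It is \emph{laminar} if $\partial_xX_\Phi(t,x,0)$ is invertible for all $t\in[0,T_\Phi]$ and $x\in\T$.
\end{definition}

We write $\Psi*\Phi$ for the pulse $\Phi$ followed by $\Psi$. For $\lambda>0$, we set $\Phi^\lambda(t,x)=\lambda^2\Phi(\lambda t,x)$, a pulse of duration $T_\Phi/\lambda$. The following properties are immediate.
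\begin{itemize}
\item[(P1)] $|V_\Phi(t,x,v)-v|\leq|\Phi|$, where $|\Phi|:=\int_0^{T_\Phi}\|\nabla\Phi(t)\|_\infty dt$.
\item[(P2)] $X_{\Phi^\lambda}(t,x,v)=X_\Phi(\lambda t,x,v/\lambda)$. Hence $\Phi^\lambda$ is laminar if $\Phi$ is, and it catches $\{|v|\leq\lambda R\}$ if $\Phi$ catches $\{|v|\leq R\}$.
\item[(P3)] If $\Phi$ catches $A$, and $\Psi$ catches the image of $A'$ by $(X_\Phi,V_\Phi)(T_\Phi)$, then $\Psi*\Phi$ catches $A\cup A'$.
\end{itemize}

\begin{definition}
A pulse on $\T^n$ is \emph{draining} if it is of the form $\Phi_2*\Phi_1$ where, for some $r>0$ and every $\alpha$,
\begin{itemize}
\item[(D1)] $\sigma_\alpha\Phi_1$ is laminar and catches $\{|v|\leq r\}$;
\item[(D2)] $\sigma_\alpha\Phi_2$ catches $\T^n\times\R^n$.
\end{itemize}
\end{definition}

The first part will remove the bulk of the plasma without focusing it. The second part will remove the tail of the distribution.

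\section{Small-time limits in the linear case}\label{sec:linear}
The first limit is a smooth version of \eqref{eq:conj}. Fix $a\in C_c^\infty(0,1)$ with $a\geq0$ and $\int a=1$.

\begin{lemma}\label{lem:impulse}
Let $\theta\in\cP$ satisfy $\|\nabla^2\theta\|_\infty<1$ in operator norm. Consider the pulse $\Phi_\varepsilon(t,x)=\varepsilon^{-1}a(t/\varepsilon)\theta(x)$, of duration $1$. Then $\Phi_\varepsilon$ is laminar for small $\varepsilon>0$, and $p_{\Phi_\varepsilon}\to\id+\nabla\theta$ uniformly as $\varepsilon\to0$.
\end{lemma}
\begin{proof}
The function $X(t,x)=X_{\Phi_\varepsilon}(t,x,0)$ solves
\begin{equation}\label{eq:duhamel}
X(t,x)=x+\int_0^{\min(t,\varepsilon)}(t-s)\,\varepsilon^{-1}a(s/\varepsilon)\,\nabla\theta(X(s,x))\,ds.
\end{equation}
For $t\leq\varepsilon$, the kernel has integral at most $\varepsilon$. Thus \eqref{eq:duhamel} and its derivative in $x$ give $X=x+O(\varepsilon)$ and $\partial_xX=I+O(\varepsilon)$ on $[0,\varepsilon]$. Inserting these bounds in \eqref{eq:duhamel}, we obtain
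$$X(t,x)=x+t\nabla\theta(x)+O(\varepsilon),\qquad\partial_xX(t,x)=I+t\nabla^2\theta(x)+O(\varepsilon),$$
uniformly on $[0,1]\times\T$. Both assertions follow.
\end{proof}

The second limit shows that a fast pulse forgets the velocities left by the previous one.

\begin{lemma}\label{lem:compose}
If $\Phi$ and $\Psi$ are laminar, then $\Psi^\lambda*\Phi$ is laminar for all large $\lambda$, and $p_{\Psi^\lambda*\Phi}\to p_\Psi\circ p_\Phi$ uniformly as $\lambda\to\infty$.
\end{lemma}
\begin{proof}
Let $u(x)=V_\Phi(T_\Phi,x,0)$. By (P2), for $t\in[0,T_\Psi]$,
$$X_{\Psi^\lambda*\Phi}\big(T_\Phi+t/\lambda,x,0\big)=X_\Psi\big(t,p_\Phi(x),u(x)/\lambda\big).$$
As $\lambda\to\infty$, the right-hand side converges to $X_\Psi(t,p_\Phi(x),0)$ in $C^1$ with respect to $x$, uniformly in $t$. The differential of this limit is invertible at every point of the compact set $[0,T_\Psi]\times\T$.
\end{proof}

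\section{Small-time limits in the nonlinear case}\label{sec:nonlinear}
We now show that the plasma can be evacuated by absorption in $\omega$, with the help of an external charge density $\beta$ located in $\omega$.

\begin{proposition}\label{prop:drain}
Assume that a draining pulse exists. Let $f^0\in\cD_\gamma^N$ have total charge $Q$, and assume (H1) or (H2). For every small enough $\tau>0$, there exist on $[0,\tau]$ functions $h_\alpha(t,x,v)$ and $\beta(t,x)$ of class $C^1$, and continuous functions $k_\alpha(t,x,v)$, such that
\begin{equation}\label{eq:drain}
\begin{cases}
\partial_t h_\alpha+v\cdot\nabla_x h_\alpha+(\sigma_\alpha\nabla\phi+F_\alpha)\cdot\nabla_v h_\alpha=\chi(x)k_\alpha,\\
\Delta\phi=\sum_\alpha q_\alpha\int h_\alpha\,dv+\beta-Q,
\end{cases}
\end{equation}
with
$$(h,\beta)=(f^0,0)\ \text{ at }t=0,\qquad (h,\beta)=(0,Q\chi)\ \text{ for }t\in[\tau/2,\tau].$$
Moreover, $\sup_t\|h_\alpha(t)\|_\gamma<\infty$, $\supp\beta(t)\subset\supp\chi$, and $h_\alpha\geq0$ if $f^0_\alpha\geq0$.
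\end{proposition}
\begin{proof}
By (P2), we may assume that the draining pulse $\Phi=\Phi_2*\Phi_1$ has duration $1/2$. We extend it by zero to $[0,1]$, and denote by $s_1$ the duration of $\Phi_1$. Set $A=1+\max_\alpha|\sigma_\alpha|(1+\|\nabla\Phi\|_\infty)$. Below, $C$ is independent of $\tau\in(0,1]$ and of the field $e$ introduced in Step 2.

\smallskip
\noindent\textbf{Step 1: rescaling.} We use the variables $s=t/\tau\in[0,1]$ and $w=\tau v$, and set
$$g^0_\alpha(x,w)=\tau^{2-n}f^0_\alpha(x,w/\tau),\qquad \widetilde F_\alpha(s,x,w)=\tau^2F_\alpha(\tau s,x,w/\tau)\,\zeta(w).$$
Under (H1) we take $\zeta=1$. Under (H2) we take $\zeta\in C_c^\infty(\R^n)$, equal to $1$ for $|w|\leq A+1$. In both cases,
\begin{equation}\label{eq:scaled}
|g^0_\alpha|+\tau|\nabla_{x,w}g^0_\alpha|\leq C\tau^{2-n}\la w/\tau\ra^{-\gamma},\qquad|\widetilde F_\alpha|+|\nabla_{x,w}\widetilde F_\alpha|\leq C\tau.
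\end{equation}

\smallskip
\noindent\textbf{Step 2: perturbed characteristics.} For $\delta\in(0,1]$, let $\mathcal B$ be the set of continuous maps $e:[0,1]\times\T^n\to\R^n$ such that $\|e(s)\|_{C^{1,1/2}}\leq\delta$ for all $s$. This set is convex, and complete for the uniform norm. By interpolation, $\nabla_xe$ is continuous in $(s,x)$ for each $e\in\mathcal B$.

Fix $e\in\mathcal B$ and a species $\alpha$, which we omit from the notation. Let $Z(s',s,z)=(X,W)(s',s,z)$ be the value at time $s'$ of the solution of
$$\dot X=W,\qquad\dot W=\sigma(\nabla\Phi+e)(s',X)+\widetilde F(s',X,W)$$
that equals $z=(x,w)$ at time $s$. The map $Z$ is $C^1$, and $|\partial_zZ|\leq C$. By the Gronwall inequality, $Z(s,0,z)$ and its derivative in $z$ differ from those of the flow of $\sigma\Phi$ by $O(\delta+\tau)$, uniformly in $(s,z)$. In view of (D1) and (D2), we can therefore fix $\delta,c,r>0$ such that the following holds for all small $\tau$, all $e\in\mathcal B$ and all species.
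\begin{itemize}
\item[(i)] $\int_0^{1/2}\chi(X(s,0,z))\,ds\geq c$ for every $z$, and $\int_0^{s_1}\chi(X(s,0,z))\,ds\geq c$ if $|w|\leq r$.
\item[(ii)] For $s\leq s_1$, the map $x\mapsto X(s,0,(x,0))$ is a diffeomorphism of $\T^n$ with $C$-Lipschitz inverse.
\item[(iii)] $|W(s',s,z)-w|\leq A$ for all $s,s',z$.
\end{itemize}
For (ii), note that the differential of this map has a uniformly bounded inverse. The map is thus a covering, and it has one sheet because it is homotopic to the identity.

Choose $\Theta\in C^\infty(\R,[0,1])$ with $\Theta(0)=1$ and $\Theta=0$ on $[c,\infty)$. We define
\begin{equation}\label{eq:g}
g^e(s,z)=g^0(Z(0,s,z))\,\Theta(\ell(s,z)),\qquad\ell(s,z)=\int_0^s\chi(X(s',s,z))\,ds'.
\end{equation}
Then $g^e$ is $C^1$ and $g^e(0)=g^0$. By (i), $g^e(s)=0$ for $s\geq1/2$. By \eqref{eq:scaled},
\begin{equation}\label{eq:majorant}
|g^e|+\tau|\nabla_zg^e|\leq Cm^e,\qquad m^e(s,z):=\tau^{2-n}\big\la W(0,s,z)/\tau\big\ra^{-\gamma}\,\mathbf 1_{\{\ell(s,z)<c\}}.
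\end{equation}
By (iii), we also have $m^e\leq C_\tau\la w\ra^{-\gamma}$, which justifies the differentiations under the integral sign below.

\smallskip
\noindent\textbf{Step 3: the density does not concentrate.} We claim that
\begin{equation}\label{eq:key}
\int_{\R^n}m^e(s,x,w)\,dw\leq C\tau^2\qquad\text{for all }(s,x)\in[0,1]\times\T^n.
\end{equation}
Fix $(s,x)$, and write $(x_0,w_0)=Z(0,s,(x,w))$.

Assume first that $s\leq s_1$. By (ii), there is a unique $x_*$ such that $X(s,0,(x_*,0))=x$. Set $u=W(s,0,(x_*,0))$, which does not depend on $w$. Since the flow is Lipschitz and $X(s,0,(x_0,w_0))=x$, we have
$$\dist\big(X(s,0,(x_0,0)),x\big)\leq C|w_0|.$$
Hence $\dist(x_0,x_*)\leq C|w_0|$ by (ii). Using the Lipschitz bound again,
$$|w-u|=\big|W(s,0,(x_0,w_0))-W(s,0,(x_*,0))\big|\leq C|w_0|.$$
It follows that $m^e\leq C\tau^{2-n}\la(w-u)/\tau\ra^{-\gamma}$, and \eqref{eq:key} holds because $\gamma>n$.

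Assume now that $s\geq s_1$. If $\ell(s,x,w)<c$, then $|w_0|>r$ by (i). Together with (iii), this gives $|w_0|\geq\la w\ra/C$. Hence $m^e\leq C\tau^{2-n+\gamma}\la w\ra^{-\gamma}$, and \eqref{eq:key} holds again.

\smallskip
\noindent\textbf{Step 4: the fixed point.} Set
$$\rho^e=\sum_\alpha q_\alpha\int g^e_\alpha\,dw,\qquad\mu^e(s)=\tau^2Q-\int_{\T^n}\rho^e(s)\,dx,$$
and define $\mathcal T(e)=\nabla\psi^e$, where
$$\Delta\psi^e=\rho^e+\mu^e\chi-\tau^2Q.$$
The right-hand side has zero mean and is continuous in $(s,x)$. By \eqref{eq:majorant} and \eqref{eq:key}, it is bounded by $C\tau$ in $C^1(\T^n)$. The Schauder estimate gives $\|\mathcal T(e)(s)\|_{C^{1,1/2}}\leq C\tau$, so $\mathcal T(\mathcal B)\subset\mathcal B$ for small $\tau$.

Let $e_0,e_1\in\mathcal B$ and $e_\lambda=(1-\lambda)e_0+\lambda e_1$. The corresponding flows are $C^1$ in $\lambda$, with $|\partial_\lambda Z|\leq C\|e_1-e_0\|_\infty$. Differentiating \eqref{eq:g} and using \eqref{eq:scaled}, we get
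$$|\partial_\lambda g^{e_\lambda}|\leq C\tau^{-1}\,m^{e_\lambda}\,\|e_1-e_0\|_\infty.$$
We integrate in $w$ and $\lambda\in[0,1]$, and apply \eqref{eq:key}. This yields
$$\|\mathcal T(e_1)-\mathcal T(e_0)\|_\infty\leq C\|\rho^{e_1}-\rho^{e_0}\|_\infty\leq C\tau\|e_1-e_0\|_\infty.$$
For small $\tau$, the map $\mathcal T$ thus has a fixed point $e=\nabla\psi^e$.

\smallskip
\noindent\textbf{Step 5: conclusion.} By \eqref{eq:g}, for each species,
$$\partial_sg^e+w\cdot\nabla_xg^e+\big(\sigma\nabla(\Phi+\psi^e)+\widetilde F\big)\cdot\nabla_wg^e=\chi(x)\,g^0(Z(0,s,z))\,\Theta'(\ell).$$
Under (H2), $g^0$ is supported in $\{|w|\leq1\}$ for small $\tau$. By (iii), $g^e$ is then supported where $\zeta=1$, so the cut-off plays no role. The function $\mu^e$ is $C^1$, as is seen from Liouville's formula
$$\int g^e(s,z)\,dz=\int g^0(z)\,\Theta\Big(\int_0^s\chi(X(s',0,z))\,ds'\Big)\exp\Big(\int_0^s(\operatorname{div}_w\widetilde F)(s',Z(s',0,z))\,ds'\Big)dz.$$
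Moreover, $\mu^e(0)=0$ and $\mu^e(s)=\tau^2Q$ for $s\geq1/2$. The functions
$$h_\alpha=\tau^{n-2}g^e_\alpha(t/\tau,x,\tau v),\qquad\phi=\tau^{-2}(\Phi+\psi^e)(t/\tau,x),\qquad\beta=\tau^{-2}(\Delta\Phi+\mu^e\chi)(t/\tau,x)$$
then have all the required properties.
\end{proof}

\section{Saturation}\label{sec:saturation}
In this section we construct a draining pulse. We work on a general flat torus $\T=E/\Gamma$, of dimension at least one unless otherwise stated.

\subsection{Bounded velocities}
Let $\mathcal G$ be the group of diffeomorphisms of $\T$ generated by the flows $e^{t\nabla\theta}$, with $t\in\R$ and $\theta\in\cP$.

\begin{lemma}\label{lem:transitive}
The group $\mathcal G$ acts transitively on $\T$.
\end{lemma}
\begin{proof}
We first show that $\{\nabla\theta(x):\theta\in\cP\}=E$ for every $x\in\T$. Let $b\in E$ be orthogonal to this subspace, and let $u$ be a distribution on $\T$ such that $\Delta u=-b\cdot\nabla\delta_x$. For every $\theta\in\cP$,
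$$\la u,\Delta\theta\ra=b\cdot\nabla\theta(x)=0.$$
Since $\Delta\theta$ can be any function of zero mean in $C_c^\infty(O)$, the distribution $u$ is constant on $O$. We may assume that this constant is zero. Now $u$ is harmonic, hence analytic, on the connected set $\T\setminus\{x\}$, so it vanishes there. Therefore $u=P(\partial)\delta_x$ for some polynomial $P$, and $|\xi|^2P(\xi)=-b\cdot\xi$ for all $\xi$. Comparing degrees gives $b=0$.

Choose $\theta_1,\dots,\theta_m\in\cP$ whose gradients at $x$ form a basis of $E$. By the inverse function theorem, the points $e^{t_1\nabla\theta_1}\circ\dots\circ e^{t_m\nabla\theta_m}(x)$ fill a neighborhood of $x$. All the orbits are thus open, and $\T$ is connected.
\end{proof}

\begin{proposition}\label{prop:slow}
Let $\Sigma\subset\R\setminus\{0\}$ be finite and let $R>0$. There exists a pulse $\Phi$ such that, for every $\sigma\in\Sigma$, the pulse $\sigma\Phi$ is laminar and catches $\{|v|\leq R\}$.
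\end{proposition}
\begin{proof}
We say that $\Phi$ is $\Sigma$-laminar if $\sigma\Phi$ is laminar for all $\sigma\in\Sigma$. In the first two steps we fix $\sigma\in\Sigma$.

\smallskip
\noindent\textbf{Step 1: reachable maps.} Let $\mathcal S$ be the closure in $C^0(\T,\T)$ of the set of maps $p_{\sigma\Phi}$, where $\Phi$ is $\Sigma$-laminar. By Lemma \ref{lem:compose}, $\mathcal S$ is stable under composition. Let $\theta\in\cP$. For large integers $j$, Lemma \ref{lem:impulse} applies to all the potentials $\sigma'\theta/(j\sigma)$, $\sigma'\in\Sigma$, and shows that $\id+j^{-1}\nabla\theta\in\mathcal S$. By the convergence of the Euler scheme,
$$e^{\nabla\theta}=\lim_{j\to\infty}(\id+j^{-1}\nabla\theta)^{\circ j}\in\mathcal S.$$
Since $\cP$ is a vector space, we conclude that $\mathcal G\subset\mathcal S$.

\smallskip
\noindent\textbf{Step 2: every particle visits $O$.} We claim that, for all $\varphi_1,\dots,\varphi_J\in\mathcal G$ and $\eta>0$, there are a $\Sigma$-laminar pulse $\Phi$ and times $t_1\leq\dots\leq t_J=T_\Phi$ such that
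\begin{equation}\label{eq:visit}
\sup_x\dist\big(X_{\sigma\Phi}(t_j,x,0),\varphi_j(x)\big)<\eta,\qquad j=1,\dots,J.
\end{equation}
The case $J=1$ is Step 1. To pass from $J$ to $J+1$, set $\varphi=\varphi_{J+1}\circ\varphi_J^{-1}\in\mathcal G$. Choose $\Phi$ satisfying \eqref{eq:visit}, and so accurately that $\varphi\circ p_{\sigma\Phi}$ is within $\eta/3$ of $\varphi_{J+1}$. By Step 1, choose a $\Sigma$-laminar $\Psi$ with $p_{\sigma\Psi}$ within $\eta/3$ of $\varphi$. By Lemma \ref{lem:compose}, the pulse $\Psi^\lambda*\Phi$ is suitable for large $\lambda$.

Let $K\subset O$ be a closed ball of positive radius. By Lemma \ref{lem:transitive} and compactness, there are $\varphi_1,\dots,\varphi_J\in\mathcal G$ such that the sets $\varphi_j^{-1}(K)$ cover $\T$. We apply the claim with $\eta$ so small that the $\eta$-neighborhood of $K$ lies in $O$. Then every trajectory of $\sigma\Phi$ that starts at rest meets $O$. The continuous function
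$$(x,v)\mapsto\int_0^{T_\Phi}\chi(X_{\sigma\Phi}(t,x,v))\,dt$$
is therefore positive on the compact set $\T\times\{0\}$. Hence $\sigma\Phi$ catches $\{|v|\leq r\}$ for some $r>0$. By (P2), $\sigma\Phi^\lambda$ catches any prescribed bounded set of velocities when $\lambda$ is large.

\smallskip
\noindent\textbf{Step 3: all the elements of $\Sigma$.} Suppose that $\Phi$ is $\Sigma$-laminar, and that $\sigma\Phi$ catches $\{|v|\leq R\}$ for all $\sigma$ in a subset $\Sigma'\subset\Sigma$. Let $\sigma'\in\Sigma\setminus\Sigma'$, and let $\Psi$ be the pulse given by Step 2 for $\sigma'$. For large $\lambda$, the pulse $\sigma'\Psi^\lambda$ catches $\{|v|\leq R+|\sigma'\Phi|\}$. By (P1), (P3) and Lemma \ref{lem:compose}, the pulse $\Psi^\lambda*\Phi$ then has the same properties for $\Sigma'\cup\{\sigma'\}$. We conclude after finitely many such steps.
\end{proof}

\subsection{Arbitrary velocities}
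\begin{proposition}\label{prop:all}
For every flat torus $\T=E/\Gamma$ and every smooth $\chi\geq0$, not identically zero, there exists a pulse that catches $\T\times E$.
\end{proposition}
\begin{proof}
We argue by induction on $\dim E$. In dimension zero, $\T$ is a point at which $\chi>0$, and the zero pulse is suitable. Let $\dim E\geq1$, and assume the result in all smaller dimensions. In the first three steps we fix a unit vector $\xi\in E$ and catch the fast particles whose direction is close to $\xi$.

\smallskip
\noindent\textbf{Step 1: the quotient torus.} Let $\Gamma^*=\{k\in E:k\cdot\Gamma\subset\Z\}$ be the dual lattice, and set
$$L=\operatorname{span}\{k\in\Gamma^*:k\cdot\xi=0\}.$$
Then $\dim L<\dim E$, and $k\cdot\xi\neq0$ for all $k\in\Gamma^*\setminus L$. Let $\Pi$ be the orthogonal projection onto $L$. The group $\Pi\Gamma$ spans $L$, and it is discrete because $L$ is spanned by vectors of $\Gamma^*$. It is thus a lattice in $L$, with dual lattice $\Gamma^*\cap L$. The projection $\Pi$ induces a map $\pi:\T\to\T':=L/\Pi\Gamma$.

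For a smooth function $h$ on $\T$, let $\overline h$ be the function on $\T'$ obtained by averaging $h$ over the fibers of $\pi$. This operation keeps exactly the Fourier modes $e^{2\pi ik\cdot x}$ with $k\in\Gamma^*\cap L$. In particular,
$$\overline{\Delta h}=\Delta\overline h,\qquad\overline{\Pi\nabla h}=\nabla\overline h.$$
Note also that $\{\overline\chi>0\}=\pi(O)$. By the induction hypothesis, there is a pulse $\Phi'=\sum_ja_j\theta_j'$ on $\T'$, associated with $\overline\chi$, which catches $\T'\times L$. Let $c>0$ be the corresponding infimum.

\smallskip
\noindent\textbf{Step 2: lifting the pulse.} The support of $\Delta\theta_j'$ is a compact subset of $\pi(O)$. Hence there is $\chi_j\in C_c^\infty(O)$, $\chi_j\geq0$, such that $\overline{\chi_j}>0$ on this support. The function
$$\varrho_j=\chi_j\cdot\big(\Delta\theta_j'/\overline{\chi_j}\big)\circ\pi,$$
where the quotient is extended by zero, belongs to $C_c^\infty(O)$ and satisfies $\overline{\varrho_j}=\Delta\theta_j'$. In particular it has zero mean, so $\varrho_j=\Delta\theta_j$ for some $\theta_j\in\cP$. The function $\overline{\theta_j}-\theta_j'$ is harmonic on $\T'$, hence constant. The pulse $\Phi=\sum_ja_j\theta_j$ therefore satisfies
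\begin{equation}\label{eq:lift}
\overline{\Pi\nabla\Phi}=\nabla\Phi'.
\end{equation}

\smallskip
\noindent\textbf{Step 3: averaging.} Consider a sequence $(X_l,V_l)$ of trajectories of $\Phi$, with arbitrary initial positions and with initial velocities $v_l$ such that $|v_l|\to\infty$ and $v_l/|v_l|\to\xi$. Set $Y_l=\pi\circ X_l$. We claim that, for every smooth function $h$ on $[0,T_\Phi]\times\T$,
\begin{equation}\label{eq:average}
\sup_{t\leq T_\Phi}\Big|\int_0^t\big(h(s,X_l(s))-\overline h(s,Y_l(s))\big)\,ds\Big|\xrightarrow[l\to\infty]{}0.
\end{equation}
The Fourier series of $h$ in $x$ converges normally. It is thus enough to consider $h=b(s)e^{2\pi ik\cdot x}$ with $k\in\Gamma^*\setminus L$, for which $\overline h=0$. Since $k\cdot\xi\neq0$, property (P1) gives $\inf_s|k\cdot V_l(s)|\to\infty$, while $\dot V_l$ is bounded uniformly in $l$. One integration by parts proves \eqref{eq:average}.

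Applying \eqref{eq:average} to $\Pi\nabla\Phi$ and using \eqref{eq:lift}, we find
$$\dot Y_l(t)=\dot Y_l(0)+\int_0^t\nabla\Phi'(s,Y_l(s))\,ds+o(1),$$
uniformly in $t$. Let $Y_l'$ be the trajectory of $\Phi'$ with the same initial position and velocity as $Y_l$. Since $\nabla\Phi'$ is Lipschitz, the Gronwall inequality gives $\sup_t\dist(Y_l,Y_l')\to0$. Applying \eqref{eq:average} to $\chi$, we obtain
$$\int_0^{T_\Phi}\chi(X_l)\,dt=\int_0^{T_\Phi}\overline\chi(Y_l')\,dt+o(1)\geq c+o(1).$$
This holds for every sequence as above. Hence there is $\eta>0$ such that $\Phi$ catches the set
$$\mathcal C(\xi,\eta)=\big\{(x,v):\ |v|>1/\eta,\ \big|v/|v|-\xi\big|<\eta\big\}.$$

\smallskip
\noindent\textbf{Step 4: conclusion.} By compactness, there are pulses $\Phi_1,\dots,\Phi_J$ catching sets $\mathcal C(\xi_j,\eta_j)$, such that the balls of center $\xi_j$ and radius $\eta_j/2$ cover the unit sphere of $E$. Let $\Phi=\Phi_J*\dots*\Phi_1$. By (P1), this pulse changes the velocities by at most $|\Phi|$. Hence, if $R$ is large enough, a particle with $|v|\geq R$ and $|v/|v|-\xi_j|<\eta_j/2$ belongs to $\mathcal C(\xi_j,\eta_j)$ when $\Phi_j$ starts. So $\Phi$ catches $\{|v|\geq R\}$.

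The other particles have velocity at most $R+|\Phi|$ at the end of $\Phi$. By Proposition \ref{prop:slow} with $\Sigma=\{1\}$, some pulse $\Psi$ catches them. By (P3), $\Psi*\Phi$ catches $\T\times E$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:slow}, with $\Sigma=\{\sigma_1,\dots,\sigma_N\}$, provides a pulse $\Phi_1$ that satisfies (D1). If $\Psi$ is given by Proposition \ref{prop:all} on $\T^n$, then
$$\Phi_2=(\sigma_N^{-1}\Psi)*\dots*(\sigma_1^{-1}\Psi)$$
satisfies (D2). A draining pulse therefore exists, and Proposition \ref{prop:drain} applies.

Let $Q$ be the common total charge, and let $\tau<T/2$ be small. We construct a solution $(h,\beta)$ of \eqref{eq:drain} on $[0,T]$ in three parts.
\begin{itemize}
\item On $[0,\tau]$, we take the solution given by Proposition \ref{prop:drain} for $f^0$.
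\item On $[\tau,T-\tau]$, we take $(h,\beta)=(0,Q\chi)$ and $k=0$.
\item On $[T-\tau,T]$, we take $(\check h(T-t,x,-v),\check\beta(T-t,x))$, where $(\check h,\check\beta)$ is given by Proposition \ref{prop:drain} for the datum $f^1(x,-v)$ and the forces $F_\alpha(T-t,x,-v)$. It solves \eqref{eq:drain} with the sources $-\check k_\alpha(T-t,x,-v)$.
\end{itemize}
The pair $(h,\beta)$ is stationary near the two junctions, so it is $C^1$. It equals $(f^0,0)$ at $t=0$, and $(f^1,0)$ at $t=T$.

Choose $M\in C_c^\infty(\R^n)$ with $M\geq0$ and $\int M=1$, and set
$$f_1=h_1+q_1^{-1}\beta(t,x)M(v),\qquad f_\alpha=h_\alpha\quad(\alpha\geq2).$$
The charge density $\rho$ of $f$ satisfies $\Delta\phi=\rho-Q$, so the total charge equals $Q$ at all times. Define $G_\alpha$ as the left-hand side of the first equation of \eqref{VP}. It is continuous. It vanishes for $x\notin\supp\chi$, where $f=h$. Thus $f$ is a classical solution that joins $f^0$ to $f^1$, and it is unique by Proposition \ref{prop:unique}. If the data are nonnegative, then so is $h$, which gives the last assertion.
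\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
We keep the functions $h$, $\beta$ and $M$ of the previous proof. Let $\widetilde\chi\in C_c^\infty(\omega)$ be nonnegative and equal to $1$ on $\supp\chi$. Since $\beta$ is $C^1$ and vanishes at $t=0$ and $t=T$, there is $\Lambda>0$ such that
$$|\beta(t,x)|\leq b(t,x):=\Lambda\,t(T-t)\,\widetilde\chi(x).$$
We set
$$f_1=h_1+\frac{\beta+b}{q_1}\,M,\qquad f_2=h_2+\frac{b}{|q_2|}\,M,\qquad f_\alpha=h_\alpha\quad(\alpha\geq3).$$
These functions are nonnegative. The charge density and the initial and final states are the same as before, and $f=h$ for $x\notin\supp\widetilde\chi$. We conclude in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $f$ be a classical solution on $[0,T]$ with $f(0)=f^0$. Its field $\nabla\phi$ is bounded and Lipschitz in $x$. Consider the characteristic $(X,V)$ that starts from $x=0$ with velocity $(R,0)$. The bounds below are uniform on $[0,T]$ as $R\to\infty$.

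Set $U(y)=(1-\cos2\pi y)/(2\pi)$. The quantity $V_1-U(X_2)$ has a bounded derivative, so $V_1=R+O(1)$. Consequently, $\dot V_2=-R\,U'(X_2)+O(1)$. The energy $H=\frac12V_2^2+R\,U(X_2)$ then satisfies $H(0)=0$ and $\dot H\leq C(1+H)$. Hence $U(X_2)=O(1/R)$, and for large $R$ the characteristic never meets $\overline\omega$. It follows that
$$f(T,X(T),V(T))=f^0(0,(R,0))>0,\qquad|V(T)|\geq R-O(1).$$
So $f(T)$ is not compactly supported.
\end{proof}

\end{document}
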